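# Multiplicities of closed geodesics on hyperbolic surfaces: the convex cocompact case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of closed geodesics of a hyperbolic surface that have exactly the same length $L$. On every closed surface, arithmetic or not, this number is $O(e^{(20/27+\varepsilon)L})$, which improves the exponent $3/4$ given by the Selberg trace formula. More generally, the bound $O(e^{(20\delta/27+\varepsilon)L})$ holds for every convex cocompact Fuchsian group with critical exponent $\delta>0$. The proof uses no spectral theory. Many geodesics of equal length force many small lenses in an arrangement of graphs of Möbius transformations, and such lenses are scarce.

## 1. Introduction

The length spectrum of a hyperbolic surface assigns to each $L>0$ a multiplicity $m(L)$, the number of oriented closed geodesics of length $L$. Multiplicities are always unbounded, as Randol [Ra] deduced from trace identities of Horowitz [Ho]. On arithmetic surfaces they reach the order $e^{L/2}/L$, see [LS]. For a closed surface the prime geodesic theorem [Hu, He], see also [Bu, Chapter 9], counts geodesics of length at most $L$ by a smooth function with error $O(e^{3L/4})$. Looking at the jumps of the counting function gives
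$$m(L)\ \ll\ e^{3L/4}. \tag{1}$$
Better error terms are available in arithmetic cases, for instance in [Iw, Ko]. For an arbitrary closed surface we know of no published bound with a smaller exponent than (1).

A convex cocompact surface of infinite area has about $e^{\delta L}/(\delta L)$ closed geodesics of length at most $L$, where $\delta<1$ is the critical exponent. Here the error terms of Naud bound $m(L)$ with some exponent smaller than $\delta$, depending on the surface [Na1], and with the exponent $\delta/2+1/4$ when $\delta>1/2$ [Na2].

In this paper we show that (1) is never sharp. For every non-elementary convex cocompact surface, closed or not,
$$m(L)\ \ll\ e^{(\frac{20}{27}\delta+\varepsilon)L},$$
see Theorem 3.2. For closed surfaces the exponent is $\frac34-\frac1{108}$, and it is below $\delta/2+1/4$ for all $\delta\le 1$. We do not reach the exponent $1/2$ of the arithmetic examples.

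Section 2 translates equalities of traces into incidences between points and graphs of Möbius transformations. Section 3 contains the counting argument. Section 4 discusses thin groups of integer matrices and the limits of the method.

Our main tool is the theorem of Sharir and Zahl [SZ] on cutting plane curves into pseudo-segments, which extends earlier work for pseudo-parabolas and circles [TT, MT]. The closest precedent is the paper of Zahl [Za], who used cuttings of circles to pass the exponent $3/2$ in the unit distance problem in $\mathbb R^3$. Grouping nearby points of a curve into triples is also a familiar device in incidence geometry, see [ST]. In our setting nearby points share long initial and final factors in the group, and cancelling these factors is the source of the gain.

## 2. Matrices of a given trace in a Fuchsian group

Throughout, $\Gamma\subset \mathrm{SL}_2(\mathbb R)$ is the preimage of a non-elementary convex cocompact Fuchsian group, that is, a finitely generated one without parabolic elements. Torsion is allowed. Its critical exponent is $\delta\in(0,1]$, with $\delta=1$ in the cocompact case. We write $m(L)$ for the number of conjugacy classes in $\Gamma$ of trace $T=2\cosh(L/2)$.

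Constants implied by $\ll$ and $O(\cdot)$ may depend on $\Gamma$ and on the parameters called $C,J,\eta,\varepsilon$, but on nothing else.

### 2.1. Norms and factorizations

Let $\|g\|$ be the operator norm and let $o=i$ in the upper half-plane. Then $\|g^{-1}\|=\|g\|$, and the distance from $o$ to $go$ is $2\log\|g\|$. Conjugating $\Gamma$ changes norms by a bounded factor, so we may assume that $o$ lies in the convex hull of the limit set. Put
$$B(t)\ :=\ \{g\in\Gamma:\ \|g\|\le t\}.$$
We use the orbit counting bound of Patterson and Sullivan [Pa, Su]:
$$|B(t)|\ \ll\ t^{2\delta},\qquad t\ge1. \tag{2}$$
Since there are no parabolic elements,
$$\operatorname{tr} g\ne 2\quad\text{for } g\in\Gamma,\ g\neq 1. \tag{3}$$

**Proposition 2.1.** There is a constant $\kappa\ge1$ with the following properties.

1. If $t_1,t_2\ge1$, then $B(t_1t_2)\subset B(\kappa t_1)\,B(\kappa t_2)$.
2. Every element of $\Gamma$ of trace $T>2$ is conjugate in $\Gamma$ to an element of $B(\kappa T)$.

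*Proof.* By convex cocompactness, there is $r$ such that each point of the convex hull is within distance $r$ of $\Gamma o$. Take $\kappa=e^r$.

If $g\in B(t_1t_2)$, the segment $[o,go]$ contains a point at distance at most $2\log t_1$ from $o$ and at most $2\log t_2$ from $go$. Choose $g_1\in\Gamma$ with $g_1o$ within $r$ of that point. Then $g=g_1\cdot g_1^{-1}g$ is the required factorization.

An element of trace $T=2\cosh(L/2)$ has its axis in the convex hull. Hence the axis of some conjugate passes within $r$ of $o$. This conjugate moves $o$ by at most $L+2r$, so its norm is at most $e^re^{L/2}\le\kappa T$. $\square$

### 2.2. Arcs that locate eigenlines

View $\mathbb P^1=\mathbb P^1(\mathbb R)$ as a circle of length $\pi$. A matrix $x\in\mathrm{SL}_2(\mathbb R)$ of trace $T>2$ has eigenvalues $\mu,\mu^{-1}$ with $\mu>T/2$. Denote the corresponding eigenlines by $\alpha(x),\omega(x)\in\mathbb P^1$. Note that $\omega(x)=\alpha(x^{-1})$.

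When a product has nearly the largest trace allowed by the norms of its factors, its eigenlines are almost determined by the outer factors.

**Proposition 2.2.** Let $C\ge1$ and $D\ge4C$, and put
$$\mathcal U\ :=\ \{g\in\Gamma:\ D/(2C)\le\|g\|\le CD\}.$$
There are closed arcs $I(g)\subset\mathbb P^1$, $g\in\mathcal U$, each at most a quarter of the circle, with the following properties.

1. Each point of $\mathbb P^1$ lies in $I(g)$ for $O(1)$ elements $g\in\mathcal U$.
2. Let $g\in B(CD)$ and $h\in\Gamma$ satisfy $\operatorname{tr}(gh)=T>2$ and $\|h\|\le CT/D$. Then $g,g^{-1}\in\mathcal U$ and
$$\alpha(gh)\in I(g),\qquad \omega(hg)\in I(g^{-1}).$$

*Proof.* Let $\xi(g)$ be the major axis of the image of the unit circle under $g$. Define
$$I(g)\ :=\ \{\xi\in\mathbb P^1:\ \sin\angle(\xi,\xi(g))\le 4C^2/D^2\}.$$
This is at most a quarter of the circle, since $4C^2/D^2\le 1/4<\sin(\pi/8)$.

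Suppose $I(g)$ meets $I(g')$. Then the angle $\theta$ between $\xi(g)$ and $\xi(g')$ is $O(D^{-2})$. Put $s=\|g\|$ and $s'=\|g'\|$. By the singular value decomposition, $g^{-1}g'$ is, up to orthogonal factors on the two sides,
$$\begin{pmatrix}(s'/s)\cos\theta&-(ss')^{-1}\sin\theta\\ ss'\sin\theta&(s/s')\cos\theta\end{pmatrix}.$$
This matrix is bounded, and discreteness of $\Gamma$ gives the first property.

For the second, $T/2<\mu\le\|g\|\|h\|$ implies $\|g\|\ge D/(2C)$. Let $v$ be a unit vector in $\alpha(gh)$, so that $\mu v=g(hv)$. For any vector $w$, the component of $gw$ orthogonal to $\xi(g)$ has length at most $|w|/\|g\|$. Therefore
$$\sin\angle(\alpha(gh),\xi(g))\ \le\ \frac{\|h\|}{\mu\|g\|}\ \le\ \frac{4C^2}{D^2}.$$
The same argument for $g^{-1},h^{-1}$ locates $\alpha(g^{-1}h^{-1})=\omega(hg)$. $\square$

The graph of a homeomorphism meets few of the rectangles formed by these arcs.

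**Corollary 2.3.** For any homeomorphism $f$ of $\mathbb P^1$, the graph of $f$ meets $I(g)\times I(g')$ for $O(D^{2\delta})$ pairs $(g,g')\in\mathcal U^2$, uniformly in $f$.

*Proof.* Take the endpoints of all arcs $I(g)$ together with their preimages under $f$. By (2) they divide $\mathbb P^1$ into $O(D^{2\delta})$ points and open intervals. As $\xi$ ranges over one such piece, the set of pairs $(g,g')$ with $\xi\in I(g)$ and $f(\xi)\in I(g')$ does not change. This set has $O(1)$ elements by Proposition 2.2. $\square$

### 2.3. A Möbius transformation from a second trace equation

Fix $T>2$ and $P\in\Gamma$. To a matrix $W\in\mathrm{SL}_2(\mathbb R)$ with $\operatorname{tr}(WP)=T$ assign the point
$$\Phi_P(W)\ :=\ \bigl(\alpha(WP),\ \omega(PW)\bigr)\ \in\ \mathbb P^1\times\mathbb P^1.$$
We have $\omega(PW)=P\,\omega(WP)$, and $WP$ is determined by its trace and its two eigenlines. Hence $\Phi_P$ is injective.

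Now impose a second equation $\operatorname{tr}(WQ)=T$, where
$$Q\in\Gamma,\qquad Q\ne P,\qquad \operatorname{tr}(P^{-1}Q)\neq T^2-2. \tag{4}$$
Put
$$x=WP,\qquad g=P^{-1}Q,\qquad d=2-\operatorname{tr}g,\qquad k=1+\frac{d}{\mu^2-1}.$$
Write $x=\mu^{-1}+(\mu-\mu^{-1})\Pi$, where $\Pi$ is the projection onto $\alpha(x)$ along $\omega(x)$. The second equation reads $\operatorname{tr}(xg)=\mu+\mu^{-1}$, which is equivalent to $\operatorname{tr}(\Pi g)=k$. In turn, this says that
$$(g-k)\,\alpha(x)\ \subset\ \omega(x).$$
Furthermore,
$$\det(g-k)\ =\ (k-1)^2+kd\ =\ d+\frac{d^2}{T^2-4}\ =\ \frac{d\,(T^2-2-\operatorname{tr}g)}{T^2-4},$$
which is nonzero by (3) and (4). Thus the matrix $P(g-k)=Q-kP$ defines a Möbius transformation of $\mathbb P^1$, possibly reversing orientation. Denote it by $f_{P,Q}$. It does not depend on $W$.

**Proposition 2.4.** Let $Q$ satisfy (4), and let $\operatorname{tr}(WP)=\operatorname{tr}(WQ)=T$.

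1. The point $\Phi_P(W)$ lies on the graph of $f_{P,Q}$.
2. If $Q'\ne Q$ also satisfies (4) and $\operatorname{tr}(WQ')=T$, then $f_{P,Q'}\ne f_{P,Q}$.

*Proof.* The first part was shown above. For the second, define $g',d',k'$ from $Q'$ and suppose that $g'-k'=c(g-k)$ for a scalar $c\ne0$. Multiplying by $x$ and taking traces gives $T(1-k')=cT(1-k)$. Hence
$$g'-1=c(g-1).$$
Now $\det(g-1)=d=-\operatorname{tr}(g-1)$, and likewise for $g'$. Taking determinants gives $d'=c^2d$, and taking traces gives $d'=cd$. Since $d\neq0$, we get $c=1$. Then $Q'=Q$, a contradiction. $\square$

### 2.4. Lenses in rectangles

We use the following result for curves of degree at most two.

**Theorem 2.5** (Sharir–Zahl [SZ]). Given $N\ge2$ distinct irreducible algebraic curves of bounded degree in $\mathbb R^2$, one can cut them at $O(N^{3/2}(\log N)^{O(1)})$ points so that any two of the resulting arcs have at most one point in common.

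A *rectangle* is a product of two closed arcs of $\mathbb P^1$, each at most a quarter of the circle. Let $\mathcal F$ be a set of Möbius transformations. We say that a rectangle *contains a lens* of $\mathcal F$ if there are distinct $f,f'\in\mathcal F$ whose graphs have two distinct common points in the rectangle.

**Proposition 2.6.** Let $|\mathcal F|\le N$. Suppose that each member of a finite indexed family of rectangles contains a lens of $\mathcal F$, and that each point of $\mathbb P^1\times\mathbb P^1$ lies in at most $K$ members. Then, for any $\eta>0$, the family has $O(KN^{3/2+\eta})$ members.

*Proof.* Choose a point at infinity in each factor $\mathbb P^1$. By averaging, we can do this so that at least half of the rectangles lie in the resulting affine plane, where they are ordinary rectangles with sides parallel to the axes. Discard the others.

In this plane the graph of $f\in\mathcal F$ is a line, or a hyperbola with one horizontal and one vertical asymptote. Distinct transformations give distinct irreducible curves. Mark the cut points provided by Theorem 2.5, and also the centers of the hyperbolas. There are $O(N^{3/2+\eta})$ marked points, so it suffices to find one in each remaining rectangle.

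Suppose that a rectangle has no marked point. Let $z_1,z_2$ be two of its points lying on the graphs of both $f$ and $f'$. The two branches of a hyperbola lie in opposite quadrants with respect to its center, so a rectangle that meets both branches contains the center. Thus $z_1,z_2$ lie on one branch of the graph of $f$.

This branch is monotone, so its part between $z_1$ and $z_2$ stays in the rectangle and is not cut. The same holds for $f'$. Two arcs of the cutting then share two points, a contradiction. $\square$

## 3. From lenses to multiplicities

### 3.1. Elements with two completions

We first bound the number of elements that can be completed to a matrix of trace $T$ in two different ways, by factors of the smallest possible order of magnitude.

**Proposition 3.1.** For each $C\ge1$ there is $D_0$ such that the following holds. Let $R\ge1$ and $D_0^2R\le A\le T$. Let $\mathcal X\subset B(CA)$, and suppose that for each $X\in\mathcal X$ there are distinct $Y_1,Y_2\in B(CT/A)$ with
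$$\operatorname{tr}(XY_1)=\operatorname{tr}(XY_2)=T.$$
Then, for any $\eta>0$,
$$|\mathcal X|\ \ll\ \left(\frac{T^4}{A^3R}\right)^{\delta}+R^{(5+\eta)\delta}. \tag{5}$$

*Proof.* Put $D=\sqrt{A/R}\ge D_0$ and $C_1=\kappa^2C$. For each $X\in\mathcal X$ fix a pair $(Y_1,Y_2)$ as in the statement. Applying Proposition 2.1 twice, also fix a factorization
$$X=UZV,\qquad U,V\in B(C_1D),\quad Z\in B(C_1R).$$
Call $Z$ the *middle* of $X$, and call $(Y_1,Y_2,U,V)$ its *type*.

Every cyclic rotation of the product $UZVY_j$ has trace $T$. A product of $Z$, $Y_j$ and one of $U,V$, taken in any order, has norm at most
$$C_1^3\,R\cdot\frac TA\cdot D\ =\ C_1^3\,\frac TD .$$
We may therefore use the arcs $I(g)$ of Proposition 2.2, with the constant $C_1^3$, to locate the eigenlines of these rotations.

Elements $P,Q$ that both lie in $B(CT/A)$, or both in $B(C_1R)$, have $|\operatorname{tr}(P^{-1}Q)|\ll T^2/D_0^4$. We take $D_0\ge4C_1^3$ so large that all such pairs with $P\neq Q$ satisfy (4).

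*The number of types.* Fix $(Y_1,Y_2)$, and let $X=UZV$ be an element with this pair. By Proposition 2.4, the point $\Phi_{Y_1}(X)$ lies on the graph of $f_{Y_1,Y_2}$. By Proposition 2.2,
$$\Phi_{Y_1}(X)=\bigl(\alpha(U\cdot ZVY_1),\ \omega(Y_1UZ\cdot V)\bigr)\ \in\ I(U)\times I(V^{-1}).$$
Corollary 2.3 leaves $O(D^{2\delta})$ possibilities for $(U,V)$. By (2) there are $O((T/A)^{4\delta})$ pairs $(Y_1,Y_2)$. So the number of types is
$$\ll\ (T/A)^{4\delta}D^{2\delta}\ =\ \left(\frac{T^4}{A^3R}\right)^{\delta}.$$
The first term of (5) thus accounts for all $X$ whose type occurs at most twice. Call the remaining elements of $\mathcal X$ *crowded*.

*The number of crowded elements.* Fix $Z\in B(C_1R)$, and let
$$\mathcal F_Z\ :=\ \{f_{Z,Z'}:\ Z'\in B(C_1R),\ Z'\ne Z\}.$$
By (2), $|\mathcal F_Z|\ll R^{2\delta}$.

Let $X=UZV$ be crowded, of type $(Y_1,Y_2,U,V)$. There are two more elements $UZ'V$ and $UZ''V$ of this type, and $Z,Z',Z''$ are distinct. The matrices
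$$W_1=VY_1U,\qquad W_2=VY_2U$$
are distinct, and cyclic invariance of the trace gives
$$\operatorname{tr}(W_jZ)=\operatorname{tr}(W_jZ')=\operatorname{tr}(W_jZ'')=T,\qquad j=1,2.$$
The points $\Phi_Z(W_1)$ and $\Phi_Z(W_2)$ are distinct, since $\Phi_Z$ is injective. By Proposition 2.4 both lie on the graphs of $f_{Z,Z'}$ and $f_{Z,Z''}$, and these two transformations are distinct. By Proposition 2.2,
$$\Phi_Z(W_j)=\bigl(\alpha(V\cdot Y_jUZ),\ \omega(ZVY_j\cdot U)\bigr)\ \in\ I(V)\times I(U^{-1}).$$
So the rectangle $I(V)\times I(U^{-1})$ contains a lens of $\mathcal F_Z$.

Distinct elements $X$ with the same middle have distinct pairs $(U,V)$. By Proposition 2.2, each point of $\mathbb P^1\times\mathbb P^1$ lies in $O(1)$ of their rectangles. Proposition 2.6, applied with $\eta/2$, now bounds the number of crowded elements with middle $Z$ by $O(R^{(3+\eta)\delta})$. Summing over the $O(R^{2\delta})$ middles gives the second term of (5). $\square$

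### 3.2. The bound for an arbitrary length

It remains to extract a set $\mathcal X$ from a large set of matrices of trace $T$. We do this by shortening the matrices step by step, until many of them merge.

**Theorem 3.2.** Let $\Gamma$ be non-elementary and convex cocompact, with critical exponent $\delta$. For any $C\ge1$, $\varepsilon>0$ and all $T>2$,
$$\bigl|\{\gamma\in\Gamma:\ \operatorname{tr}\gamma=T,\ \|\gamma\|\le CT\}\bigr|\ \ll\ T^{\frac{40}{27}\delta+\varepsilon}. \tag{6}$$
Consequently,
$$m(L)\ \ll\ e^{(\frac{20}{27}\delta+\varepsilon)L}.$$

*Proof.* The second bound follows from the first and Proposition 2.1, since $T=2\cosh(L/2)\le 2e^{L/2}$.

Let $S$ be the set in (6) and $M=|S|$. Fix a positive integer $J$ and put $q=T^{1/J}$. Starting with $S_J=S$, we construct surjections
$$S_J\longrightarrow S_{J-1}\longrightarrow\cdots\longrightarrow S_0,\qquad S_j\subset B(C\kappa^{J-j}q^j).$$
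Given $S_{j+1}$, use Proposition 2.1 to write each $g\in S_{j+1}$ as
$$g=g'g'',\qquad g'\in B(C\kappa^{J-j}q^j),\quad g''\in B(\kappa q).$$
Send $g$ to $g'$, and let $S_j$ be the image. By (2), the fibers of this map have $O(q^2)$ elements, and $|S_0|\ll1$.

We may assume $M\ge2|S_0|$. Then for some $0\le j<J$,
$$|S_{j+1}|-|S_j|\ \ge\ \frac{M}{2J}.$$
Let $\mathcal X\subset S_j$ consist of the elements with at least two preimages in $S_{j+1}$. The bound on the fibers gives
$$M\ \ll\ q^2\,|\mathcal X|. \tag{7}$$

Put $A=q^j$. Each $X\in\mathcal X$ is the image of two distinct elements $XY_1,XY_2$ of $S$. Each $Y_i$ is a product of $J-j$ elements of $B(\kappa q)$, so $\|Y_i\|\le\kappa^JT/A$. Thus $\mathcal X$ is a set of the kind considered in Proposition 3.1, with the constant $C\kappa^J$.

Write $|\mathcal X|=H^\delta$. Since $\mathcal X\subset B(C\kappa^JA)$, the bound (2) gives $A\gg H^{1/2}$. Fix $\eta>0$ and take
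$$R=H^{1/(5+2\eta)}.$$
Then $A/R\gg H^{3/10}$. So Proposition 3.1 applies once $H$ exceeds a constant, and it gives
$$H^\delta\ \ll\ \left(\frac{T^4}{H^{3/2}R}\right)^{\delta}+H^{\delta\frac{5+\eta}{5+2\eta}}.$$
For $H$ beyond a constant, the last term is absorbed by the left hand side. We conclude that
$$H^{\frac52+\frac1{5+2\eta}}\ \ll\ T^4,$$
and this also holds trivially for bounded $H$.

As $\eta\to0$, the exponent on the left tends to $27/10$. By (7), $M\ll T^{2/J}H^\delta$. Taking $\eta$ small and $J$ large in terms of $\varepsilon$ proves (6). $\square$

**Corollary 3.3.** A closed orientable hyperbolic surface has $O(e^{(20/27+\varepsilon)L})$ closed geodesics of length exactly $L$.

**Remark 3.4.** In the extremal case the product $UZVY$ cuts a geodesic into four segments, of lengths about
$$\tfrac{6}{27}L,\qquad \tfrac{8}{27}L,\qquad \tfrac{6}{27}L,\qquad \tfrac{7}{27}L.$$
Too large a multiplicity yields many configurations with $U$ and $V$ fixed, three choices of $Z$ and two choices of $Y$, in which all six geodesics have length $L$. The three choices of $Z$ give two curves. The two choices of $Y$ give two common points of these curves, and the shared segments $U,V$ keep the points close together.

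## 4. Thin groups and the limits of the method

*Integer matrices.* Let $\Gamma\subset\mathrm{SL}_2(\mathbb Z)$ be non-elementary, finitely generated and without parabolic elements. A matrix of trace $T>2$ and norm $O(T)$ has $O(T)$ possible diagonals. The diagonal determines the product of the other two entries, and this product is nonzero. The divisor bound therefore estimates the left hand side of (6) by $O(T^{1+\varepsilon})$. Theorem 3.2 is stronger whenever $\delta<27/40$, although it makes no use of integrality. See [BK] for conjectures on trace multiplicities in thin semigroups.

*The role of the cutting exponent.* Suppose that Proposition 2.6 holds with $N^{\beta}$ in place of $N^{3/2}$, where $1\le\beta\le2$. The second term of (5) becomes $R^{(2+2\beta+\eta)\delta}$, and the proof of Theorem 3.2 gives
$$m(L)\ \ll\ e^{(\theta\delta+\varepsilon)L},\qquad \theta=\frac{4(1+\beta)}{6+5\beta}.$$
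Cutting the curves at all their intersection points corresponds to $\beta=2$. It gives $\theta=3/4$, the exponent in (1). Theorem 2.5 corresponds to $\beta=3/2$ and $\theta=20/27$. Even $\beta=1$ would give only $\theta=8/11$, so this argument cannot decide whether $m(L)\ll e^{(1/2+\varepsilon)L}$ holds on every closed surface.

*Cusps and short intervals.* Proposition 2.1 uses compactness of the convex core, and we make no claim for surfaces with cusps. Proposition 2.4 uses exact equality of traces, so the argument as given does not count geodesics with lengths in an interval.
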